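\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Case}[1]{\smallskip\noindent\textit{Case #1.}}
\newcommand{\Step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\begin{document}

\title[A power saving for near-integer distances]{A sharp power saving for planar sets\\ avoiding near-integer distances}
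\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_2(X,\delta)$ be the largest number of points in a disc of radius $X$ whose distances all stay at least $\delta$ away from the integers. Erd\H{o}s asked how this quantity grows. Konyagin proved that $N_2(X,\delta)=O_\delta(X^{1/2})$, and a construction of S\'ark\"ozy approaches the exponent $1/2$ as $\delta\to0$. We show that the exponent $1/2$ is not attained for any fixed $\delta$, and we determine the order of the deficit. There is an absolute constant $c>0$ such that, for every $\delta\in(0,1/2)$,
\[
X^{1/2-6\sqrt\delta}\ll N_2(X,\delta)\ll_\delta X^{1/2-c\sqrt\delta}.
\]
The main step uses Bourgain's discretised sum-product theorem to show that, at typical scales, such a set lies within square-root distance of polynomial curves.
\end{abstract}

\maketitle

\section{Introduction}

Write $\|t\|$ for the distance from $t$ to the nearest integer. Given $\delta\in(0,1/2)$, call a set $P\subset\R^d$ \emph{$\delta$-avoiding} if
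\[
\|\,|a-b|\,\|\ge\delta\quad\text{for all distinct }a,b\in P,
\]
and let $N_d(X,\delta)$ be the largest size of a $\delta$-avoiding subset of a ball of radius $X$. We think of $\delta$ as fixed and of $X$ as large.

The planar problem goes back to Erd\H{o}s (see \cite{EG} and \cite[Problems 465 and 466]{Blo}), who expected $N_2(X,\delta)$ to be unbounded but $o(X)$. Graham and S\'ark\"ozy confirmed these expectations \cite{Sar1,Sar2}, and S\'ark\"ozy went on to construct sets with $X^{1/2-\delta^{1/7}}$ points for small $\delta$. In 2001 Konyagin \cite{Kon} proved that $N_2(X,\delta)=O_\delta(X^{1/2})$, which has remained the best upper bound. Recently Goenka and Moore \cite{GM} carried both arguments to higher dimensions. They obtained $N_d(X,\delta)=O_{d,\delta}(X^{d/2})$, together with an almost linear lower bound for $d=3$ and a linear one for $d=4$ when $\delta$ is small.

The planar bounds meet only in the limit $\delta\to0$. For each fixed $\delta$ they differ by a power of $X$, which leaves the following part of Erd\H{o}s's problem open.

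\begin{question}\label{q:main}
Is $N_2(X,\delta)=X^{1/2-o(1)}$ for some fixed $\delta>0$? If not, how does the exponent depend on $\delta$?
\end{question}

Our main result answers the first part in the negative.

\begin{theorem}\label{thm:upper}
There is an absolute constant $c>0$ such that $N_2(X,\delta)=O_\delta(X^{1/2-c\sqrt\delta})$ for every $\delta\in(0,1/2)$.
\end{theorem}

A binary variant of S\'ark\"ozy's construction shows that this is sharp apart from the value of $c$.

\begin{theorem}\label{thm:lower}
For every $\delta\in(0,1/2)$ and $X\ge8$, we have $N_2(X,\delta)\ge(X/8)^{1/2-6\sqrt\delta}$.
\end{theorem}

Thus $N_2(X,\delta)=X^{1/2-\Theta(\sqrt\delta)}$ once $X$ is large in terms of $\delta$.

Konyagin's proof sums a positive definite kernel over pairs of points, and the exponent $1/2$ is the decay rate of that kernel. To pass it we need to know what a large avoiding set looks like. We sort its pieces of diameter $\ell$ into three kinds. A \emph{straight} piece lies within about $\sqrt\ell$ of a line. Its distances are governed by a parabolic model, and this is where the saving $\sqrt\delta$ arises (Lemma~\ref{lem:parabolic}). A \emph{curved} piece lies within about $\sqrt\ell$ of a polynomial graph, but not of a line. Such pieces flatten too quickly to make up for the loss at the straight scales. All other pieces are \emph{wild}, and most of the work goes into showing that wild scales are negligible (Proposition~\ref{prop:wild}).

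That part of the proof is in the spirit of Vinogradov's method. Sums of distance functions give many polynomials that are biased modulo one on a wild piece. We prove that a set which is spread out at all scales admits few such polynomials, however sparse it is (Proposition~\ref{prop:spectrum}). The deep input is a theorem of Bourgain \cite{Bou}. Related flattening results are known for fractal measures on the parabola \cite{OPP} and for self-similar measures on curves \cite{AK}. We also borrow Wolff's two-ends reduction \cite{Wol}, the averaging behind Pinsker's entropy formula, and the use of almost additive maps by He and de Saxc\'e \cite{HdS}.

Section~\ref{sec:upper} contains the proof of Theorem~\ref{thm:upper}, and Section~\ref{sec:lower} that of Theorem~\ref{thm:lower}. Section~\ref{sec:conclusion} records two open problems.

\section{Upper bound}\label{sec:upper}

We first state the main ingredients and deduce Theorem~\ref{thm:upper} from them. Their proofs occupy the rest of the section.

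\subsection{Conventions and main ingredients}

We put $e(t)=e^{2\pi it}$, and $U\ll V$ means $U=O(V)$. Most arguments concern a sequence of sets with $X\to\infty$, and we pass to subsequences freely. We write $U\lesssim V$ for $U\le X^{o(1)}V$, and $U\approx V$ for $U\lesssim V\lesssim U$. A subset is \emph{dense} if its relative size is $\gtrsim1$. Exponents such as $s,t,u$ are fixed before $X\to\infty$, and estimates are uniform in the points, cells and polynomials involved.

\begin{lemma}\label{lem:bias}
If $A$ and $B$ are disjoint nonempty subsets of a $\delta$-avoiding set, then there is a positive integer $n\ll_\delta1$ with $|\E_{a\in A,b\in B}\,e(n|a-b|)|\gg_\delta1$.
\end{lemma}

\begin{proof}
The Fej\'er kernel of order $\lceil\delta^{-2}\rceil$ has constant term $1$, and is at most $1/4$ where $\|t\|\ge\delta$. Average it over the distances $|a-b|$.
\end{proof}

The next lemma treats the parabolic model. Here $\Delta x$ and $\Delta y$ denote the differences between the coordinates of two distinct points.

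\begin{lemma}\label{lem:parabolic}
There is an absolute constant $c_0\in(0,10^{-4})$ with the following property. Let $\delta\in(0,1/2)$ and $L\ge1$. If all pairs in $S\subset\R\times[0,L]$ satisfy
\[
|\Delta x|\ge1\quad\text{and}\quad\Bigl\|\frac{(\Delta y)^2}{2\Delta x}\Bigr\|\ge\delta,
\]
then $|S|\ll_\delta L^{1-c_0\sqrt\delta}$.
\end{lemma}

A \emph{cell structure of degree $D$} on a sequence of finite planar sets consists of nested partitions into \emph{$s$-cells}, for $0\le s\le1$, and a nondecreasing function $f$ with $f(s)\ge s$. Each $s$-cell $C$ must have diameter $\lesssim X^{1-s}$, and must come with a polynomial $p_C$ of degree at most $D$ such that
\[
|y-p_C(x)|\lesssim X^{1-f(s)}\quad\text{for all }(x,y)\in C.
\]
Let $\sigma>0$. The scale $s$ is \emph{$\sigma$-branching} if, for $0<u\le\sigma$, a vertical strip of width $X^{1-s-u}$ contains a proportion $\lesssim X^{-\sigma u}$ of any $s$-cell. It is \emph{$\sigma$-wild} if the same bound also holds for all strips $|y-q(x)|\le X^{1-f(s)-u}$ with $\deg q\le D$, and moreover $f'(s)$ exists and
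\[
\sigma\le f'(s)\le D,\qquad 2f(s)\le1+s-\sigma.
\]
The last inequality says that the width of a cell is much larger than the square root of its length.

\begin{proposition}\label{prop:wild}
For any cell structure on a sequence of $\delta$-avoiding sets and any $\sigma>0$, every compact set of $\sigma$-wild scales has measure zero.
\end{proposition}

At a branching scale $s$, each cell contains $D+1$ points whose abscissae are $\gtrsim X^{1-s}$ apart. So a polynomial of degree at most $D$ which is bounded by $K$ on the abscissae of the cell is $\lesssim K$ on any interval of length $\lesssim X^{1-s}$ containing them. We refer to this fact as \emph{interpolation}.

\subsection{Proof of Theorem~\ref{thm:upper}}

Put
\[
\eta=c_0\sqrt{\delta/2},\qquad\alpha=\frac{1-\eta}2,\qquad\beta=\frac12-\frac\eta{400},\qquad\beta'=\frac12-\frac\eta{800}.
\]
Suppose for contradiction that $N_2(X,\delta)\ge X^{\beta'}$ for arbitrarily large $X$. After enlarging $X$ by a factor $X^{o(1)}$, we may assume that $X=R^n$ with $R=2^n$. We then have a $\delta$-avoiding set $P\subset[0,X)^2$ with $|P|\gtrsim X^{\beta'}$ and at most one point in each unit square. The \emph{squares of level $i$} are the grid squares of side $XR^{-i}$, and the scale $s$ corresponds to the level $\lfloor sn\rfloor$.

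\Step{1}{choosing coordinates}
Pigeonhole from the bottom level upwards. This replaces $P$ by a dense subset for which all occupied squares of a given level have the same number of occupied children, up to a factor $2$. The number of occupied squares at scale $s$ is then $\approx X^{h(s)}$ for a Lipschitz function $h$. The squares form a cell structure of degree $1$ with $f(s)=s$. A straight strip of relative width $X^{-u}$ meets $\lesssim X^u$ subsquares of relative side $X^{-u}$, so every $s\in(0,1)$ with $h'(s)>1$ is wild. By Proposition~\ref{prop:wild}, $h$ is $1$-Lipschitz.

Rotate the coordinate axes at random, keeping the squares. Two points at distance $r$ have $|\Delta x|\le r'$ with probability $O(r'/r)$. As $h$ is $1$-Lipschitz, the expected number of $b\in P$ with $|x_a-x_b|\le3XR^{-i}$ is $\lesssim|P|X^{-h(i/n)}$ for each $a\in P$. Fix a rotation for which this bound holds at all levels for half of the points $a$, and keep only those points. Now the points of $P$ in a vertical strip of width $XR^{-i}$ lie in $\lesssim1$ squares of level $i$.

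\Step{2}{fitting curves}
Let $\ve>0$ be sufficiently small in terms of $\eta$, and let $D=\lceil1/\ve\rceil$. We build a cell structure of degree $D$, beginning with the single cell $P$ of width $2X$. Given a cell of level $i-1$ and width $w$, cut it into \emph{pieces} using the squares of level $i$. From each piece, repeatedly remove the points in a strip $|y-q(x)|\le w'$ until half of the piece is gone. Here $\deg q\le D$, the width $w'$ is a power of two in $[1,\max(1,R^{-\ve}w)]$, and the strip is chosen to maximise
\[
(w')^{-\ve}\cdot\#\{\text{remaining points in the strip}\}.
\]
The removed sets are the cells of level $i$. Maximality has three consequences. First, $w'\ll XR^{-i}$. Second, a strip of width $\theta w'\ge1$ contains a proportion $O(\theta^\ve)$ of the new cell. Third, since the old strip is covered by $O(R^\ve)$ admissible ones, each piece yields $O((Rw/w')^\ve)$ cells of width $w'$.

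Pigeonhole again, at a total cost $(\log X)^{O(n)}=X^{o(1)}$. On each level $i$ we make four quantities constant up to a factor $2$: the width $w_i$, the original size of the cells, the number $m_i$ of pieces per parent, and the number $m_i'$ of cells per piece. Each surviving cell is then dense in its original. By Helly's selection theorem we may define
\[
f(s)=1-\lim\log_Xw_{\lfloor sn\rfloor},\qquad\zeta(s)=\lim\log_X\prod_{i\le sn}m_i.
\]
The third consequence gives $\prod_im_i'\lesssim X^{2\ve}$. Together with Step~1, this shows that for $s<t$,
\begin{gather}
\text{an $s$-cell contains $\lesssim X^{\zeta(t)-\zeta(s)+2\ve}$ $t$-cells,}\label{eq:count}\\
\text{a vertical strip of width $X^{1-t}$ holds a proportion $\lesssim X^{\zeta(s)-\zeta(t)}$ of an $s$-cell.}\label{eq:vertical}
\end{gather}
In particular $\zeta(0)=0$, $\zeta(1)\ge\beta'-2\ve$, and $\zeta$ is $1$-Lipschitz.

We have $f'\ge\ve$ almost everywhere on $\{f<1\}$, and $f'>D$ only on a set of measure at most $\ve$. Every scale with $\zeta'>0$, $\ve\le f'\le D$ and $2f<1+s$ is wild. Proposition~\ref{prop:wild} therefore gives a compact set $G\subset(0,1)$ of branching scales such that
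\begin{equation}\label{eq:G}
2f(s)\ge1+s\text{ on }G,\qquad\zeta'=0\text{ off $G$, except on a set of measure at most }2\ve.
\end{equation}
For a cell $C$, let $k_C$ be the maximum of $|p_C''|$ over the horizontal projection of its square. For $s\in G$, put
\[
\Lambda(s)=\limsup\log_X\max_{s\text{-cells }C}X^{3(1-s)}k_C^2.
\]
By interpolation, $p_C$ has slope $\lesssim1$ there and $\Lambda(s)\le1-s$.

\Step{3}{straight scales}
We claim that $\zeta'(s)\le\alpha$ whenever $s\in G$, $\Lambda(s)\le0$ and $\zeta'(s)$ exists. Put $\ell=X^{1-s}$ and let $0<u<(1-s)/3$. An $s$-cell lies within $\lesssim\sqrt\ell$ of a line. By \eqref{eq:vertical}, it contains $\gtrsim X^{\zeta(s+u)-\zeta(s)}$ points whose abscissae are $\ell X^{-u}$-separated. Take the line as the $x$-axis, and keep a proportion $\gg\delta$ of these points whose new abscissae agree modulo one to within $\delta/4$. Their distances are $|\Delta x|+(\Delta y)^2/(2|\Delta x|)+o(1)$, so $\|(\Delta y)^2/(2\Delta x)\|\ge\delta/2$. After a rescaling $(x,y)\mapsto(x/\kappa^2,y/\kappa)$, Lemma~\ref{lem:parabolic} applies with $L\lesssim X^{u/2}$. Hence $\zeta(s+u)-\zeta(s)\le\alpha u$.

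\Step{4}{curves flatten}
Let $s<t$ lie in $G$. By interpolation and \eqref{eq:G}, the polynomials of a $t$-cell and of the $s$-cell containing it differ by $\lesssim X^{(1-s)/2}$ over the smaller cell. Therefore
\begin{equation}\label{eq:flatten}
\Lambda(t)\le\max\{\Lambda(s)-3(t-s),\ t-s\}.
\end{equation}

Next we choose a starting scale. The function $\zeta(s)-\beta s$ is $1$-Lipschitz. The last times at which it takes the values in $[0,\beta'-\beta-2\ve]$ thus form a set of measure at least $\beta'-\beta-2\ve$, on which $\zeta'\ge\beta$ almost everywhere. So there is $s_0\in G$ with $1-s_0\gg\eta$ and
\[
\zeta(t)-\zeta(s_0)\ge\beta(t-s_0)\quad\text{for all }t\in[s_0,1].
\]
Put $L=\Lambda(s_0)$. A \emph{gap} is a bounded component $(a,b)$ of $\R\setminus G$ to the right of $s_0$, and its \emph{shadow} is the interval $[b,b+(b-a)/3]$. We may pass through $G$ from $s_0$ to any later point in finitely many steps, each of which is either a gap or as short as we please. Iterating \eqref{eq:flatten} along such a chain shows that $\Lambda(t)>0$ only if $t\le s_0+L/3$ or $t$ lies in a shadow. So on $[s_0,1]$, outside a set of measure $2\ve$,
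\begin{equation}\label{eq:balance}
\zeta'-\alpha\le\begin{cases}
-\alpha&\text{off }G,\\
1-\alpha&\text{at points of $G$ in $[s_0,s_0+L/3]$ or in a shadow},\\
0&\text{elsewhere}.
\end{cases}
\end{equation}
As $1-\alpha\le3\alpha$, each gap outweighs its shadow. Integrating over $[s_0,1]$ gives $(\beta-\alpha)(1-s_0)\le\max(L,0)/3+2\ve$, and hence $L\gg\eta^2$.

From now on we label the scale $s_0+Lt$ by $t$, and we write $\zeta(t)$ for $(\zeta(s_0+Lt)-\zeta(s_0))/L$. This is defined at least on $[0,1]$, and $\beta t\le\zeta(t)\le t$. The number $\ve'=2\ve/L$ is as small as we wish. Any interval $(a,b)$ that misses $G$ satisfies
\begin{equation}\label{eq:gap}
a\ge\beta b-\ve'.
\end{equation}

\Step{5}{a curved piece branches at the middle scales}
We claim that
\begin{equation}\label{eq:middle}
\zeta(1-t)-\zeta(t)\ge\beta-t-\ve'\quad\text{for }0.34\le t\le0.495.
\end{equation}
Put $\lambda=X^{1-s_0}$, and choose a cell $C$ at the starting scale with $T\coloneqq\lambda^3k_C^2\approx X^L$. Let $w=\lambda k_C\lesssim1$. Move the origin to a point of the graph of $p_C$ over $C$, and subtract from $y$ the tangent line there, of slope $m$ say. Then divide $x$ by $\lambda$ and $y$ by $\lambda w$. In the new coordinates $C$ has diameter $\lesssim1$ and $\max|p_C''|\approx1$. A cell of scale $t'\in G$ has horizontal extent $\lesssim T^{-t'}$ and lies within $\lesssim T^{-(1+t')/2}$ of its graph.

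If $t'<t''\le0.66$ are the ends of an interval missing $G$, or are close together, then $t''\le(1+t')/2$ by \eqref{eq:gap}. Interpolation along a chain shows that all graphs at scales of $G$ up to $0.66$ have slope $\lesssim1$. Using the last point of $G$ before $1-t$, we see that the $(1-t)$-cells in $C$ have diameter $\lesssim T^{t-1}$.

Let $A$ and $B$ be the left and right thirds of $C$. By \eqref{eq:vertical}, their horizontal separation is $\gtrsim1$. For $a\in A$ and $b\in B$, put $(\Delta x,\Delta y)=b-a$ and $v=v(a,b)=\Delta y/\Delta x$. All these slopes lie in $[-V+1,V-1]$ for some $V\lesssim1$. The original distance between $a$ and $b$ is
\[
\lambda\Delta x\sqrt{1+(m+wv)^2}=\chi(b-a)+T\Delta x\,\psi(v),
\]
where $\chi$ is linear, and $\psi''\approx1$ and $|\psi'''|\lesssim1$ on $[-V,V]$. The gradient of $\Delta x\,\psi(v)$ with respect to $b$ is $\omega(v)=(\psi-v\psi',\psi')$, and $\omega'(v)=\psi''(v)(-v,1)$.

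Let $j$ be the integer given by Lemma~\ref{lem:bias}. Split $B$ into its intersections $Q$ with the $(1-t)$-cells, choose $b_Q\in Q$, and put
\[
S_Q(v)=\E_{b\in Q}\,e\bigl(j\chi(b)+jT\omega(v)\cdot(b-b_Q)\bigr).
\]
Linearising the phase on $Q$ costs $\lesssim T^{2t-1}=o(1)$. So for sets $Q$ making up a proportion $\gg_\delta1$ of $B$, we have $|S_Q(v(a,b_Q))|\gg_\delta1$ for a proportion $\gg_\delta1$ of the points $a\in A$.

Now $v(a,b_Q)$ is within $\lesssim T^{-1/2}$ of $q(x_a)$, where $q$ is a divided difference of $p_C$. The largest coefficient of $q'$ is $\approx1$. By \eqref{eq:vertical}, we have $|q'(x_a)|\gtrsim1$ after deleting a proportion $o(1)$ of $A$. Then $v(a,b_Q)$ lies in a given interval of length $T^{-t}$ for a proportion $\lesssim T^{-\zeta(t)}$ of the points $a$. Since $|S_Q'|\lesssim T^t$, we obtain
\[
\sum_Q\frac{|Q|}{|B|}\int_{-V}^V|S_Q(v)|^2\,dv\gtrsim T^{\zeta(t)-t}.
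\]
On the other hand, $|\int_{-V}^Ve(\omega(v)\cdot\xi)\,dv|\lesssim(1+|\xi|)^{-1/2}$, as one sees by integrating by parts where $|(-v,1)\cdot\xi|\ge|\xi|^{1/2}$. By \eqref{eq:count}, \eqref{eq:vertical} and $\zeta(t')\ge\beta t'$, the same sum is therefore
\[
\lesssim\#\{Q\}\cdot\max_{b\in B}\E_{b'\in B}(1+T|b-b'|)^{-1/2}\lesssim T^{\zeta(1-t)+\ve'-\beta}.
\]
This proves \eqref{eq:middle}.

\Step{6}{the contradiction}
We find $t\in[0.34,0.495]$ with
\begin{equation}\label{eq:window}
\zeta(1-t)-\zeta(t)\le\alpha(1-2t)+\ve'.
\end{equation}
The initial interval in \eqref{eq:balance} ends at $1/3$, so only the shadows matter. If no gap or shadow contains $0.495$, take $t=0.495$. Every shadow meeting $[t,1-t]$ then comes from a gap inside $[t,1-t]$, and \eqref{eq:window} follows.

Otherwise let $(a,b)$ be the leftmost gap whose union with its shadow contains $0.495$. It exists because only finitely many gaps exceed any given length. Take $t=\max(a,0.34)$. Within $[t,1-t]$, the shadows of earlier gaps are covered by $(a,b)$ and its shadow, and later shadows are outweighed by their own gaps. The shadow of $(a,b)$ is outweighed in the same way if $a\ge0.34$. If $a<0.34$, then \eqref{eq:gap} gives $b-a\le0.503b$, so $b\ge0.423$ and
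\[
b-0.34\ge0.19b\ge\frac{1-\alpha}\alpha\cdot\frac{b-a}3.
\]
Thus $(t,b)$ already outweighs the shadow, and \eqref{eq:window} holds again.

Comparing \eqref{eq:middle} with \eqref{eq:window} gives $\eta/400+2\ve'\ge\eta(1-2t)/2\ge\eta/200$. This is false for small $\ve$, which proves the theorem.\qed

\subsection{The parabolic model}

\begin{proof}[Proof of Lemma~\ref{lem:parabolic}]
Put $\eta=c_0\sqrt\delta$ and $\theta=10^{-3}$. For a pair of points, write $\rho=(\Delta y)^2/(2\Delta x)$ and $s=|\Delta x/\Delta y|$. Implied constants in this proof are absolute. Note that $|\Delta x|\le(\Delta y)^2/(2\delta)$, so the ordinates are $\sqrt{2\delta}$-separated.

Choose an interval $I$ with $|I|\ge1$ maximising $|S\cap(\R\times I)|/|I|^{1-\eta}$. Suppose that the maximum is large in terms of $\delta$. Then $\tau=1/|I|$ is small in terms of $\delta$. Discard the points outside $\R\times I$ and rescale parabolically so that $I=[0,1]$. The uniform probability measure $\mu$ on $S$ satisfies
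\begin{equation}\label{eq:frostman}
\mu(\R\times J)\le\max(|J|,\tau)^{1-\eta}\quad\text{for all intervals }J.
\end{equation}
The abscissae are now $\tau^2$-separated, and $|S|\ge\tau^{\eta-1}$.

\Step{1}{the gaps are small}
Let $g_1\ge g_2\ge\cdots$ be the gaps between consecutive ordinates. Delete the $N$ largest gaps and apply \eqref{eq:frostman} to the $N+1$ remaining intervals. By concavity,
\[
1\le(N+1)^\eta\bigl(1-g_1-\dots-g_N+(N+1)\tau\bigr)^{1-\eta}.
\]
Hence $g_N\ll\eta\log(2N)/N+\tau$, and
\begin{equation}\label{eq:gaps}
\sum_{n\ge N}\frac{g_n^2}\delta\ll c_0^2\,\frac{\log^2(2N)}N+\frac\tau\delta.
\end{equation}
Let $x=\varphi(y)$ be the piecewise linear curve through $S$. Let $V(y)=g/\delta$ when $y$ lies in a gap of length $g$, so that $|\varphi'|\le V$. By \eqref{eq:gaps}, all pairs have $|\Delta x|\ll c_0^2$.

There is an absolute $\ell_0>0$ such that at least half of the points $(x_0,y_0)\in S$ are \emph{good}, meaning that $y_0\in[\ell_0,1-\ell_0]$ and
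\begin{equation}\label{eq:good}
\int_{y_0-\ell}^{y_0+\ell}V\le\ell^{2-\theta}\quad\text{for }\tau/\delta\le\ell\le\ell_0.
\end{equation}
To see this, let $\ell$ be dyadic and $N=\lceil\ell^{\theta/4-1}\rceil$. The points within $\ell$ of the $N$ largest gaps have measure $O(\ell^{\theta/8})$. Over the other points, the left side of \eqref{eq:good} has $\mu$-integral $O(\ell^{2-\theta/2})$, by \eqref{eq:frostman} and \eqref{eq:gaps}. Apply Markov's inequality and sum over $\ell$.

\Step{2}{removing the dependence on $\delta$}
Let $\sigma$ be smaller than a suitable absolute constant. We claim that pairs of good points satisfy
\begin{equation}\label{eq:avoid}
\|\rho\|\ge\sigma^{4\theta}\quad\text{whenever }|\Delta y|\ge\sigma\text{ and }s\ge\sigma^{3/2}.
\end{equation}
We may assume that $\sigma^{4\theta}>\delta$, so that $\sigma^2>\tau/\delta$. We have $|\Delta x|\le|\Delta y|^{2-\theta}$: this follows from \eqref{eq:good} if $|\Delta y|\le\ell_0$, and from the smallness of $c_0$ otherwise. So $|\rho|\ge\sigma^\theta/2$.

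Suppose that $|\rho-m|<\sigma^{4\theta}$ for an integer $m\ne0$. Then $s\le|\Delta y|$. Let $J$ and $J'$ be the intervals of radius $\ell=s\sigma^{3\theta}$ around the two ordinates, and put $\kappa=\sigma^{\theta/2}$. By \eqref{eq:good}, the mean of $V$ on each is at most $\kappa^2s$. By the Hardy--Littlewood maximal inequality, outside a proportion $O(\kappa)$ of each interval we have $V\le\kappa s$ and $\varphi$ is $\kappa s$-Lipschitz. Call the remaining ordinates \emph{typical}. Extend $\varphi$ from them to a function $\tilde\varphi$ that is $\kappa s$-Lipschitz on each of $J$ and $J'$.

On $J\times J'$, the function $(y-y')^2/(2\tilde\varphi(y)-2\tilde\varphi(y'))$ has partial derivatives of constant sign and of size $(1+O(\kappa))/s$. At the centre it equals $m+O(\kappa\ell/s)$. So it equals $m$ along the graph of a $2$-bilipschitz function over the middle half of $J$. This graph contains a pair of typical ordinates. Each lies in a gap of length at most $\kappa\delta s$, over which $\varphi$ varies by at most $\kappa^2\delta s^2$. Moving to endpoints of these gaps gives two points of $S$ with $|\rho-m|\ll\kappa\delta$. This contradiction proves \eqref{eq:avoid}.

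\Step{3}{positivity}
We now use a parabolic version of Konyagin's argument. Let $\tau^{1.1}\le\sigma\ll c_0^2$, and put $r=1-\sigma^{4\theta}/100$. The functions
\[
K_k(x,y)=\int_\R e^{-\pi\sigma^2\xi^2}e\bigl(k\xi y-\tfrac12k\xi^2x\bigr)\,d\xi=(\sigma^2+ikx)^{-1/2}\exp\Bigl(\frac{-\pi k^2y^2}{\sigma^2+ikx}\Bigr)
\]
are positive definite, and hence so is $K=\sum_{k\ge1}k^{3/2}r^kK_k$. We integrate $K(\Delta x,\Delta y)$ over pairs of good points, including the diagonal, with respect to $\mu\times\mu$.

We always have $|K|\ll\sigma^{-1.01}$. Pairs with $|\Delta y|\le\sigma^{0.9}$ have measure $O(\sigma^{0.89})$, so they contribute $O(\sigma^{-0.12})$. Consider the other pairs. If $s<\sigma^{1.01}$, then every exponential factor has modulus at most $\exp(-\sigma^{-0.02})$, and the contribution is $O(1)$. If $s\ge\sigma^{1.01}$, then $\sigma^2/|\Delta x|\le\sigma^{0.09}$, and expanding gives
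\[
K=|\Delta x|^{-1/2}e^{-\pi\sigma^2/s^2}\Bigl(e^{\pm i\pi/4}\frac{re(\rho)}{(1-re(\rho))^2}+O(\sigma^{0.06})\Bigr).
\]
By \eqref{eq:avoid}, the fraction equals $-1/(4\sin^2\pi\rho)$ up to a relative error of $1/10$. So $\operatorname{Re}K$ is negative for these pairs, and is at most $-c\sigma^{-1/2}$ if also $\sigma\le|\Delta x|<2\sigma$. Positivity now shows that the good pairs with $\sigma\le|\Delta x|<2\sigma$ have measure $O(\sigma^{0.38})$.

The pairs with $|\Delta x|<\tau^{1.1}$ have measure $O(\tau^{-0.9}/|S|)=O(\tau^{0.09})$. Summing over dyadic $\sigma$ gives $1/4\ll c_0^{0.76}+\tau^{0.09}$, which is false when $c_0$ and $\tau$ are small.
\end{proof}

\subsection{Polynomial phases on self-affine sets}

In this subsection the large parameter is $T$, and $\lesssim$ hides factors $T^{o(1)}$. We write $n\Gamma$ for an $n$-fold sumset and $|\cdot|$ for volume. We write $\cN(S,Q)$ for the number of translates of $Q$ needed to cover $S$.

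An \emph{approximate group} is a symmetric bounded open set $\Gamma$, in a space of fixed dimension, with $\cN(2\Gamma,\Gamma)\lesssim1$. For a symmetric convex body $Q$, put $\Gamma(Q)=2\Gamma\cap Q$. We use three standard facts.
\begin{itemize}
\item[(A1)] For fixed $n$ and $K\lesssim1$, the set $n\Gamma\cap KQ$ is covered by $\lesssim1$ translates of $\Gamma(Q)$.
\item[(A2)] If $S$ is a dense subset of a translate of $\Gamma$, then $\cN(S,Q)\approx|\Gamma|/|\Gamma(Q)|$.
\item[(A3)] $|\Gamma(Q_1)|\,|\Gamma(Q_2)|\lesssim|\Gamma(Q_1)+\Gamma(Q_2)|\,|\Gamma(Q_1\cap Q_2)|$.
\end{itemize}
For (A1), note that a translate of $\Gamma$ meets a translate of $Q/2$ inside a translate of $\Gamma(Q)$. The same remark and a packing argument give (A2). For (A3), use (A1) to bound the convolution of the two indicator functions.

Fix $\sigma>0$, positive integers $D,M,N$, and $\gamma\in(0,D]$. Let $W$ be the span of the monomials $x^iy^j$ with $j\le M$ and $i+Dj\le N$, taken modulo constants. It is invariant under translations and under the substitutions $y\mapsto y+q(x)$ with $\deg q\le D$. We say that we are in the \emph{isotropic case} if $\gamma=D=1$ and $M=N$.

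Let $A$ be a finite planar set, with partitions into $s$-cells for rational $s\in[0,1]$. Suppose that each $a\in A$ lies on the graph of a polynomial $p_a$ of degree less than $\gamma$, and that $x_a$ and the coefficients of $p_a$ have size $\lesssim1$. Let $\Gamma\subset W$ be an approximate group. We assume the following.
\begin{itemize}
\item[(S1)] If $a$ and $a'$ share an $s$-cell, then $|x_a-x_{a'}|\lesssim T^{-s}$, and $|p_a(x)-p_{a'}(x)|\lesssim T^{-\gamma s}$ for $|x-x_a|\le T^{-s}$.
\item[(S2)] For $0<u\le1$, a proportion $\lesssim T^{-\sigma u}$ of an $s$-cell lies in any vertical strip of width $T^{-s-u}$, or in any strip $|y-q(x)|\le T^{-\gamma s-u}$ with $\deg q\le\gamma$.
\item[(S3)] For each $a$ in a dense subset of $A$, there is a dense subset $\Sigma_a$ of a translate of $\Gamma$ such that $|\E_C\,e(g)|\gtrsim1$ for all $g\in\Sigma_a$ and all cells $C\ni a$.
\end{itemize}

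\begin{proposition}\label{prop:spectrum}
Assume \textup{(S1)--(S3)}. Let $Q$ be the unit cube of $W$, and let $\gamma_*=\min(\gamma,1)$. Then, for $0<v\le\gamma_*/2$,
\[
\cN(\Gamma,Q)\lesssim T^{i_0(M+1)v/\gamma_*}\,\cN(\Gamma,T^vQ).
\]
Here $i_0$ depends only on $\sigma$ and $M$. In the isotropic case it depends only on $\sigma$.
\end{proposition}

The point is that the exponent does not grow with $N$. We need two lemmas. The first rests on the following theorem of Bourgain \cite{Bou} (see also \cite[Section~3]{BD}). For every $\kappa>0$ there are $k\in\mathbb N$ and $\ve_1,\ve_2>0$ with the following property. If $|\xi|$ is large, and a probability measure $\mu$ on $[1/2,1]$ gives mass at most $\rho^\kappa$ to all intervals of radius $\rho\in[|\xi|^{-1},|\xi|^{-\ve_1}]$, then
\[
\Bigl|\int e(\xi h_1\cdots h_k)\,d\mu(h_1)\cdots d\mu(h_k)\Bigr|\le|\xi|^{-\ve_2}.
\]

\begin{lemma}\label{lem:ring}
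There is $k=k(\sigma)$ with the following property. Let $R\to\infty$, and let $\mu$ be a probability measure on $[-R^{o(1)},R^{o(1)}]$ with $\mu(J)\le R^{o(1)}|J|^{\sigma/2}$ for intervals of length at least $R^{-5}$. For each fixed $n\ge k$ there is $r_0=R^{-o(1)}$ such that every $c\in[-r_0,r_0]$ is within $R^{-3+o(1)}$ of a sum of at most $k$ terms $\pm h_1\cdots h_n$, with all $h_i\in\operatorname{supp}\mu$.
\end{lemma}

\begin{proof}
Restrict to a dyadic interval and rescale, so that $\mu$ lives on $[1/2,1]$. By Bourgain's theorem, a bounded symmetrised sum of products has a law $\nu$ with $\hat\nu\ge0$ and $\hat\nu(\xi)\le|\xi|^{-2}$ for $K\le|\xi|\le R^4$, where $K=R^{o(1)}$ tends to infinity. Smooth $\nu$ at scale $R^{-3}$ with a compactly supported positive definite bump. By Fourier inversion the resulting density is positive on $|c|\le1/(10K)$. To increase the number of factors, multiply by a fixed element of the support.
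\end{proof}

For a vector $\bb$ and a set $I$ of coordinates, let $\bb_I$ agree with $\bb$ on $I$ and vanish elsewhere. A function $H$ is \emph{submodular} if $H(\bp\wedge\bq)+H(\bp\vee\bq)\le H(\bp)+H(\bq)$, with minima and maxima taken coordinatewise.

\begin{lemma}\label{lem:split}
Let $H$ be Lipschitz and submodular on $\R^m$. Let $\bw\in\R^m$ and $\bb\in(0,\infty)^m$, and let $I=\{i:w_i/b_i>r\}$ for some $r$. Let $\psi(s,v)$ be a smooth compactly supported probability density, and put $\bp=s\bw+v\bb$. Then, as $u\to0^+$, the nonnegative quantity
\[
\Phi_I=H(\bp+u\bb_I)+H(\bp+u\bb_{I^c})-H(\bp)-H(\bp+u\bb)
\]
satisfies $\iint\Phi_I\psi=O(u^2)$.
\end{lemma}

\begin{proof}
Put $\bar H(\bc)=\iint(H(\bp+\bc)-H(\bp))\psi$, which is submodular. We consider $\bc$ and $t$ of size $O(u)$, and ignore errors $O(u^2)$. Moving derivatives onto $\psi$ shows that
\begin{equation}\label{eq:linear}
\bar H(\bc+t\bb)=\bar H(\bc)+tB,\qquad\bar H(t\bw)+\bar H(-t\bw)=0,
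\end{equation}
where $B=-\iint H(\bp)\,\partial_v\psi$. In particular $\iint\Phi_I\psi=\bar H(u\bb_I)+\bar H(-u\bb_I)$.

Suppose that $t>0$, that $\bc\ge0$ on a set $J$, and that $\bc\le0$ off $J$. Submodularity and \eqref{eq:linear} give
\begin{align*}
\bar H(\bc+t\bb_J)-\bar H(\bc)&\ge\bar H(\bc_J+t\bb_J)-\bar H(\bc_J)=\bar H(\bc_J-t\bb_{J^c})-\bar H(\bc_J)+tB\\
&\ge\bar H(-t\bb_{J^c})+tB=\bar H(t\bb_J).
\end{align*}
By \eqref{eq:linear}, the conclusion persists if a multiple of $\bb$ is added to $\bc$. Write $\bw=t_0\bb+\sum_lt_l\bb_{I_l}$, where the $I_l$ are the nontrivial superlevel sets of $w_i/b_i$ and $t_l>0$. Add the terms one at a time, and do the same for $-\bw$ using the complementary sets. This yields
\[
0=\bar H(t\bw)+\bar H(-t\bw)\ge\sum_l\bigl(\bar H(tt_l\bb_{I_l})+\bar H(-tt_l\bb_{I_l})\bigr).
\]
Each summand is nonnegative, so each vanishes up to $O(u^2)$. Take $t=u/t_l$, where $I_l=I$.
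\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
We show that a typical window of $\Gamma$ is almost invariant under a ring of differential operators. If the window were large, this ring would produce a line segment in $\Gamma$, and (S3) forbids that.

\Step{1}{choosing a window}
For a vector $\bq=(q_{ij})$, let $Q_a(\bq)\subset W$ be the box in which the coefficient of $(x-x_a)^i(y-p_a(x))^j$ is at most $T^{q_{ij}}$ in size. By compactness, there is a dense set $A'$ of points satisfying (S3) for which the functions
\[
\bq\mapsto\log_T\bigl(\cN(\Gamma,Q_a(\bq))/\cN(\Gamma,Q)\bigr)
\]
converge locally uniformly to a common Lipschitz function $H$. We have $H(0)=0$, and $H$ is submodular by (A1)--(A3).

Let $w_{ij}=i+\gamma j$. Let $b_{ij}=1$ if $j=0$, and $b_{ij}=\gamma_*$ otherwise. We call $w_{ij}/b_{ij}$ the \emph{rank} of the monomial. With $k$ from Lemma~\ref{lem:ring}, put $i_0=k+1$ in the isotropic case and $i_0=k(M+1)+1$ otherwise. Put $d=i_0(M+1)$. It suffices to show that $H(s\bw+v\bb)+dv$ is nondecreasing in $v$ for $s,v\in(0,1/2)$, since we may then let $s\to0$.

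Suppose not. Then $-B>d$ in \eqref{eq:linear} for some $\psi$ supported in $(0,1/2)^2$. By Lemma~\ref{lem:split}, there is $d'>d$ such that, for each small $u$, some rational $(s,v)\in\operatorname{supp}\psi$ has
\[
H(\bp)-H(\bp+u\bb)\ge d'u\quad\text{and}\quad\Phi_I\le u^{3/2}\text{ for all superlevel sets $I$ of the rank}.
\]
Let $u\to0$ sufficiently slowly as $T\to\infty$, and put $R=T^u$. For the rest of the proof $\lesssim$ hides factors $R^{o(1)}$, which absorb all earlier errors.

Choose an $s$-cell in which $A'$ is dense. Let $A''$ be its intersection with $A'$, and fix $a\in A''$. Put
\[
Z=T^s(x-x_a),\quad Y=T^{\gamma s}(y-p_a(x)),\quad Q^-=Q_a(\bp),\quad Q^+=Q_a(\bp+u\bb).
\]
We use the basis $T^{vb_{ij}}Z^iY^j$, in which $Q^-$ is the unit cube and $Q^+\subset RQ^-$. The set $E=\Gamma(Q^+)+Q^-$ satisfies $\cN(2E,E)\lesssim1$ and
\begin{equation}\label{eq:Elarge}
|E|\gtrsim R^{d'}.
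\end{equation}

\Step{2}{a ring of operators}
Call a linear map $S$ on $W$ \emph{absorbed} if $\cN(SE,E)\lesssim1$. Sums, differences and products of boundedly many absorbed maps are absorbed. Maps of norm $\lesssim R^{-2}$ are absorbed too, and we may neglect them.

Let $I$ be a superlevel set of the rank. Put $\Gamma_1=\Gamma(Q_a(\bp+u\bb_I))$ and $\Gamma_2=\Gamma(Q_a(\bp+u\bb_{I^c}))$. The bound on $\Phi_I$ and (A3) give $|\Gamma_1+\Gamma_2|\gtrsim|\Gamma(Q^+)|$. By Ruzsa's covering lemma \cite[Section~3]{Tao}, $\Gamma(Q^+)$ is covered by $\lesssim1$ translates of $2\Gamma_1+2\Gamma_2$. The coordinate projection onto $I$ maps this last set into $2\Gamma_1+4Q^-$, so it is absorbed. Hence the projection $\Pi_\rho$ onto the monomials of any given rank $\rho$ is absorbed. It follows that, for any absorbed map, the component that lowers ranks by a given amount is absorbed.

Let $a'\in A''$. By (S1), its coordinates are $Z'=Z-Z(a')$ and $Y'=Y-q(Z)$, where $\deg q<\gamma$ and all coefficients are $\lesssim1$. Let $U$ be the substitution $g(Z,Y)\mapsto g(Z',Y')$. If $\gamma<1$, the entries of $U$ that take monomials with $j\ge1$ to monomials with $j=0$ are $\lesssim T^{-(1-\gamma)v}\le R^{-10}$. In that case we delete these entries, both from $U$ and from $\partial_Y$. Then $U-1$ strictly lowers ranks, and $U^{\pm1}$ preserve $Q^-$ and $Q^+$ up to factors $\lesssim1$. So $a$ and $a'$ define the same notion of absorption, and the projections $U\Pi_\rho U^{-1}$ belonging to $a'$ are absorbed. Therefore so is
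\[
\sum_\rho(U\Pi_\rho U^{-1})\Pi_\rho=U.
\]
With $m=\dim W$, the map $-m!\log U$ is an integer polynomial in $U$. We obtain an absorbed operator
\[
D_{a'}=h\,\partial_Z+r(Z)\,\partial_Y,\qquad r(Z)=\sum_{n<\gamma}r_nZ^n,
\]
with coefficients $\lesssim1$. The flow of $D_{a'}/m!$ carries $a$ to $a'$ in unit time, so
\begin{equation}\label{eq:flow}
m!\,Z(a')=h,\qquad m!\,Y(a')=\sum_n\frac{r_n}{n+1}Z(a')^n.
\end{equation}
By (S2), Lemma~\ref{lem:ring} applies to the distribution of $h$ as $a'$ ranges over $A''$.

\Step{3}{operators with real coefficients}
Fix $(i,j)$ with $i\ge i_0$. Let $W_{ij}$ be spanned by the monomials $(i',j')$ with $j'<j$, or with $j'=j$ and $i'\le i$. Write $g_{ij}$ for the $(i,j)$ coordinate of $g$. We claim that there are $\ell\in\{T^vZ,T^{\gamma v}Y\}$ and $c_*\gtrsim1$ such that, for each $|c|\le c_*$, some absorbed map $S_c$ satisfies
\begin{equation}\label{eq:Sc}
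S_cg\in c\,g_{ij}\,\ell+Q^-\quad\text{for all }g\in2E\cap W_{ij}.
\end{equation}
The choice $\ell=T^{\gamma v}Y$ occurs only when $\gamma<1$.

On polynomials in $Z$ alone, $D_{a'}$ acts as $h\partial_Z$. By Lemma~\ref{lem:ring}, for $n\ge k$ and small $c$, some absorbed map acts on them as $c\,\partial_Z^n$ up to an error $\lesssim R^{-3}$. So it is enough to find an absorbed map of norm $\lesssim1$ that sends each $g\in W_{ij}$ to a polynomial in $Z$ of degree at most $i'$, for some $i'>k$, whose coefficient in degree $i'$ is a fixed multiple $\approx1$ of $g_{ij}$. We then take $n=i'-1$ and $\ell=T^vZ$. For $j=0$ the identity will do. For $j\ge1$ there are four cases.

\Case{1} The isotropic case. By (S2), some $D_{a'}$ has norm $\gtrsim1$. Before defining $W_{ij}$, rotate $(Z,Y)$ so that this operator is a multiple of $\partial_Y$. This is harmless, since (S2) implies the same bound, with $\sigma/2$ in place of $\sigma$, for straight strips in every direction. Now use $D_{a'}^j$.

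\Case{2} $\gamma>1$. It suffices to find an absorbed map $L=\kappa Z^n\partial_Y$ with $|\kappa|\approx1$, and to use $L^j$. For $n\ne\gamma-1$, the term $r_nZ^n\partial_Y$ is a component of $D_{a'}$, so it is absorbed. If $\gamma$ is an integer, the remaining component is $h\partial_Z+r_{\gamma-1}Z^{\gamma-1}\partial_Y$. The commutator of two of these is $(\gamma-1)(hr_{\gamma-1}'-h'r_{\gamma-1})Z^{\gamma-2}\partial_Y$. Suppose that all the coefficients so obtained are at most $R^{-\ve}$, for a fixed $\ve>0$. Compare each point with one for which $|h|\gtrsim1$. By \eqref{eq:flow}, the set $A''$ then lies within $\lesssim R^{-\ve}$ of a curve $Y=\mu Z^\gamma$, where $\mu=0$ unless $\gamma$ is an integer. This contradicts (S2).

\Case{3} $\gamma=1$, outside the isotropic case. Here $r$ is a constant. Write a homogeneous polynomial of degree $n$ in the operators $D_{a'}$ as
\[
S=\xi(S)\,\partial_Z^n+\upsilon(S)\,\partial_Z^{n-1}\partial_Y+\cdots.
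\]
Let $\mathcal S$ be the set of sums of at most $k$ signed products of $k+1$ operators $D_{a'}$. We claim that some sum $L$ of at most four elements of $\mathcal S$ has $|\xi(L)|\le R^{-2}$ and $|\upsilon(L)|\gtrsim1$. We can then neglect the first term of $L$ and use $L^j$, with $i'=i-jk$.

Suppose instead that $|\xi(L)|\le R^{-2}$ always implies $|\upsilon(L)|\le R^{-\ve}$. For $t\in[0,r_0]$, Lemma~\ref{lem:ring} gives $S_t\in\mathcal S$ with $|\xi(S_t)-t|\lesssim R^{-3}$. Put $\mu=\upsilon(S_{r_0})/r_0$ and $\phi(t)=\upsilon(S_t)-\mu t$. Writing $2t$ as $t'$ or $t'+r_0$, with $t'\in[0,r_0]$, we get $|2\phi(t)-\phi(t')|\le R^{-\ve}$. As $\phi$ is bounded, $\sup|\phi|\le R^{-\ve}$. Thus $\upsilon(S)=\mu\xi(S)+O(R^{-\ve})$ for every $S\in\mathcal S$ with $|\xi(S)|\le r_0$.

By (S2) there are two operators $D_{a'},D_{a''}$ with $|h|\approx1$ whose ratios $r/h$ differ by $\gtrsim1$. By Lemma~\ref{lem:ring}, we can choose $S$ of degree $k$ so that $D_{a'}S$ and $D_{a''}S$ lie in $\mathcal S$ and both have $1\lesssim|\xi|\le r_0$. Their ratios $\upsilon/\xi$ are both within $\lesssim R^{-\ve}$ of $\mu$. But $\upsilon/\xi$ is additive under products, so these ratios differ by $\gtrsim1$. This is a contradiction.

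\Case{4} $\gamma<1$. Again $r$ is a constant, and $|r|\gtrsim1$ for some $a'$ by (S2). Let $L$ be the component of this $D_{a'}$ that lowers ranks by $1$. It acts as $r\partial_Y$ on the monomials that involve $Y$. For any $a'$, the component that lowers ranks by $1/\gamma$ acts as $h\partial_Z$ on those monomials and annihilates the others. Apply $L^{j-1}$, and then apply Lemma~\ref{lem:ring} with $n=i-1$ to the latter components. This gives \eqref{eq:Sc} with $\ell=T^{\gamma v}Y$.

\Step{4}{a segment in the approximate group}
Let $E_{ij}=\{g_{ij}:g\in2E\cap W_{ij}\}$, so that $|E_{ij}|\ll R$. Fubini's theorem and $\cN(4E,E)\lesssim1$ give $|E|\lesssim\prod|E_{ij}|$. At most $d$ monomials have $i<i_0$. By \eqref{eq:Elarge}, there are $(i,j)$ with $i\ge i_0$ and a fixed $\ve\in(0,1)$ such that $|E_{ij}|\ge R^{2\ve}$.

Choose an interval $J$, of length $R_1\ge1$, maximising $|E_{ij}\cap J|/|J|^\ve$. Then $R^\ve\ll R_1\ll R$. The uniform probability measure on $E_{ij}\cap J$ gives mass at most $(t/R_1)^\ve$ to intervals of length $t\ge1$. Fix $n>1/\ve$. Let $t_l,t_l'$ be independent samples from this measure, and let $c_l$ be independent and uniform in $[-c_*,c_*]$, where we may assume $c_*\le1$. Then
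\[
\mathbb P\Bigl(\Bigl|\sum_{l\le n}c_l(t_l-t_l')\Bigr|\le1\Bigr)\lesssim\E\,\frac1{1+\max_l|t_l-t_l'|}\ll\frac1{R_1}.
\]
So for some choice of the $c_l$, the set $\sum_lc_l(E_{ij}\cap J)+[-1,1]$ has measure $\gtrsim R_1$. Its diameter is $O(R_1)$. By \eqref{eq:Sc}, its product with $\ell$ is covered by $\lesssim1$ translates of $E$. Taking differences within one translate, we find a set $F$ of reals with
\[
\operatorname{diam}F\ll R_1,\qquad|F|\gtrsim R_1,\qquad F\ell\subset2E\subset4\Gamma+2Q^-.
\]

\Step{5}{the contradiction}
Let $C$ be the $(s+v)$-cell of $a$. Since $w_{ij}\ge b_{ij}$, the elements of $Q^-$ have oscillation $\lesssim1$ on $C$. By (S3), there is $\theta\gtrsim1$ such that $|\E_C\,e(g)|\gtrsim1$ throughout $\Sigma=\Sigma_a+\theta Q^-$. By (A2),
\[
|\Sigma+F\ell|\lesssim\cN(\Gamma,Q^-)\lesssim|\Sigma|.
\]
However, (S2) shows that $\ell$ takes values in a given interval of length $1/R_1$ on a proportion $\lesssim R_1^{-\sigma/2}$ of $C$. By Plancherel's theorem, for every $g$,
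\[
\int_{|t|\ll R_1}|\E_C\,e(g+t\ell)|^2\,dt\lesssim R_1^{1-\sigma/2}.
\]
So every segment of length $O(R_1)$ parallel to $\ell$ meets $\Sigma$ in measure $\lesssim R_1^{1-\sigma/2}$. Working on one line at a time, we get $|\Sigma+F\ell|\gtrsim R_1^{\sigma/2}|\Sigma|$. This contradiction completes the proof.
\end{proof}

\subsection{Wild scales}

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
Suppose that $G$ is a compact set of $\sigma$-wild scales with positive measure. After shrinking $G$ and $\sigma$, we may assume that $f$ is $(D+1)$-Lipschitz on $G$, and that one of the following holds.
\begin{itemize}
\item \emph{Round case:} $f(s)=s$ and $f'(s)=1$ on $G$. We may then take $D=1$ and all $p_C$ constant.
\item \emph{Thin case:} $f(s)\ge s+\sigma$ on $G$.
\end{itemize}
Fix a density point $s_0$ of $G$, and put $\lambda=X^{1-s_0}$. Let $K$ be a large constant and $J$ a much larger integer. Constants called $c_1,c_2,c_3$ are positive and do not depend on $J$ or $K$. Choose $s_1,s_2\in G$ with
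\[
1\le J(s_1-s_0)\le2,\qquad K\le J(s_2-s_0)\le2K.
\]
Define $W$ with $M=N=3J$ in the round case. In the thin case take $M=\lceil3/\sigma\rceil$ and $N=3J+DM$. In both cases $N\ll J$ and $\dim W\ll JM$.

For $s\in G$ and a point $a$ with $s$-cell $C$, let $Q_s(a)\subset W$ consist of the polynomials with oscillation at most $1$ on the box
\[
|x-x_a|\le X^{1-s},\qquad|y-p_C(x)|\le X^{1-f(s)}.
\]
In coordinates normalised to this box, $Q_s(a)$ is comparable to the unit cube. For $s<t$ in $G$, interpolation shows that the $t$-box lies in an $X^{o(1)}$-dilate of the $s$-box. Conversely, the normalised coordinates of the $t$-box are $\lesssim X^{t-s}$ and $\lesssim X^{(2D+1)(t-s)}$ on the $s$-box. Hence
\begin{equation}\label{eq:nested}
X^{-o(1)}Q_s(a)\subset Q_t(a)\subset X^{3N(t-s)+o(1)}Q_s(a).
\end{equation}

\Step{1}{sums of distance functions are spread out}
Take an $s_0$-cell $C_0$, an $s_1$-cell $A\subset C_0$, and $a_0\in A$. As $s_0$ is branching, there is a set $B$, containing a third of $C_0$, which lies on one side of $a_0$ at horizontal distance $\gtrsim\lambda$. For $b\in B$, the distance to $b$ is analytic in the variables $x-x_{a_0}$ and $y-p_{C_0}(x)$ on a polydisc of radius $\gtrsim\lambda$. (In the round case take $p_{C_0}=y_{a_0}$.) Truncating its Taylor series gives $g_b\in X^{1+o(1)}Q_{s_0}(a_0)$. The error is $\lesssim X^{-2}$ on $A$, and on a complex neighbourhood of its box of comparable dimensions.

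We claim that, for some $k\ge c_1JM$, independent uniform points $b_1,\dots,b_k\in B$ have the following property. Outside an event of probability $o(1)$,
\begin{equation}\label{eq:spread}
g_{b_1}+\dots+g_{b_k}\text{ lies in any given translate of $Q_{s_1}(a_0)$ with probability}\lesssim X^{-c_2k}.
\end{equation}
In each case we show that the translate determines, to within $\lesssim X^{-c_3}$, the value of a smooth map of the normalised points $(b_l-a_0)/\lambda$, or of their abscissae. The first two derivatives of this map will be $\lesssim1$, and its Jacobian will be $\gtrsim1$ with probability $1-o(1)$. The inverse function theorem then confines the abscissae to $\lesssim1$ cubes of side $X^{-c_3}$. As $s_0$ is branching, this gives \eqref{eq:spread}.

In the thin case, use a scale of $G$ slightly before $s_0$. It shows that $C_0$ and the box of $A$ lie within $\lesssim\lambda X^{-2c_3}$ of a line of slope $\mu$, where $|\mu|\lesssim1$ and $c_3\le\sigma/4$. On that box,
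\[
\partial_y^2|a-b|=\frac{(\Delta x)^2}{|a-b|^3}=\frac{1+O(X^{-2c_3+o(1)})}{(1+\mu^2)^{3/2}\,|\Delta x|}.
\]
Since $s_1$ is wild, elements of $Q_{s_1}(a_0)$ have $|\partial_y^2g|\lesssim X^{2f(s_1)-2}\le\lambda^{-1}X^{-\sigma/2}$. Put $z_l=(x_{b_l}-x_{a_0})/\lambda$. The translate thus determines $\sum_l(z_l-z)^{-1}$ to within $\lesssim X^{-2c_3}$ for $|z|\le X^{-2/J}$. It therefore determines the power sums $\sum_lz_l^{-i}$, for $1\le i\le k\coloneqq\lfloor c_3J/2\rfloor$, to within $\lesssim X^{-c_3}$. Their Jacobian is a Vandermonde determinant times factors $\approx1$. It is $\gtrsim1$ with probability $1-o(1)$, because $s_0$ is branching.

In the round case, regard $z_l=(b_l-a_0)/\lambda$ as a complex number. As $\lambda\ge X^\sigma$, the translate determines the Taylor coefficients of $\sum_l|z-z_l|$ at $0$, of orders $1$ to $\sigma J/4$, to within $\lesssim X^{-\sigma/2}$. We have
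\[
|z-z_l|=|z_l|(1-z/z_l)^{1/2}(1-\bar z/\bar z_l)^{1/2},
\]
and no binomial coefficient vanishes. So we know $\sum_l|z_l|\,q(1/z_l)$ for each fixed real polynomial $q$ on $\R^2$ of degree at most $\sigma J/4$ with $q(0)=0$. Put $k=\lfloor\sigma J/16\rfloor^2$. By Hermite interpolation in each variable, such polynomials can have arbitrary values and gradients on a square grid of $k$ points off the axes. So some $2k\times2k$ minor of the derivative of our map is not identically zero. Up to powers of the $|z_l|$, this minor is a polynomial.

It remains to check that a polynomial $q$ of bounded degree and norm $\approx1$ satisfies $|q|>X^{-\ve}$ on a proportion $1-o(1)$ of the normalised cell $C_0$, for each fixed $\ve>0$. We can then apply this to one point $z_l$ at a time. We use induction on the degree, and may assume that $\nabla q$ has norm $\approx1$. Choose $0<u<\ve/2$ with $s_0+u\in G$. By induction, $|\nabla q|\ge X^{-u/2}$ at a proportion $1-o(1)$ of the points. In an $(s_0+u)$-cell containing such a point, the set $|q|\le X^{-\ve}$ lies in a straight strip of relative width $\lesssim X^{-u/2}$. This strip holds a proportion $o(1)$ of the cell, since $s_0+u$ is wild. The proof of \eqref{eq:spread} is complete.

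\Step{2}{an approximate group of biased polynomials}
Call $|\E_A\,e(g)|$ the \emph{bias} of $g$. Lemma~\ref{lem:bias} and H\"older's inequality give a bounded $n$ with $\E_{a\in A}|\E_{b\in B}\,e(ng_b(a))|^{2k}\gg_{\delta,k}1$. Expand, and fix the $k$ conjugated variables. We find $g_*$ such that $n\sum_lg_{b_l}-g_*$ has bias at least $2\theta_0$ with probability $\gg_{\delta,k}1$, for a constant $\theta_0>0$.

Let $\Omega$ be the interior of $X^2Q_{s_0}(a_0)$, and let $\theta_{i+1}=\theta_i^2/2$. Let $\Sigma_i$ be the set of $g\in2^i\Omega$ with bias greater than $\theta_i$. By \eqref{eq:spread},
\[
|\Sigma_0|\gtrsim X^{c_2k}|Q_{s_1}(a_0)|.
\]
By the Cauchy--Schwarz inequality, the difference of two random elements of $\Sigma_i$ lies in $\Sigma_{i+1}$ with probability at least $\theta_{i+1}$. The sets $\Sigma_i$ increase, and $|\Sigma_i|\le(2^iX)^{O_J(1)}|\Sigma_0|$. So we can choose a slowly growing or bounded index $i=i(X)$ with $\theta_{i+1}\gtrsim1$ and $|\Sigma_{i+1}|\lesssim|\Sigma_i|$.

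The additive energy of $\Sigma_i$ is then $\gtrsim|\Sigma_i|^3$. For a bounded open set with this property, the Balog--Szemer\'edi--Gowers theorem \cite[Section~5]{Tao} provides an approximate group $\Gamma$ with $|\Gamma|\approx|\Sigma_i|$, a translate of which contains a dense subset $\Sigma$ of $\Sigma_i$.

Let $g\in\Sigma$. The maximal cells $C\subset A$ with $|\E_C\,e(g)|<\theta_i/2$ are disjoint, so they miss a proportion at least $\theta_i/2$ of $A$. By Fubini's theorem, for each $a$ in a dense set $A'\subset A$ there is a dense set $\Sigma_a\subset\Sigma$ such that
\begin{equation}\label{eq:allcells}
|\E_C\,e(g)|\gtrsim1\quad\text{for all $g\in\Sigma_a$ and all cells $C$ with }a\in C\subset A.
\end{equation}
By \eqref{eq:nested} and compactness, we may shrink $A'$ so that
\[
F(s)=\lim\log_X\cN(\Gamma,Q_s(a)),\qquad s\in G\cap[s_1,s_2],
\]
exists and is the same for all $a\in A'$. Extend $F$ linearly across the gaps of $G$. By \eqref{eq:nested}, it is Lipschitz with constant $O(J^2M)$.

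We have $F(s_1)\ge c_2k$. By (A2), $F(s_2)$ is at most the corresponding exponent for $\Omega$. In the coordinates of the $s_0$-box, the monomials of degree greater than $3J/K$ in $x$ are $\lesssim X^{-3}$ on the $s_2$-box. So $F(s_2)\le2(M+1)(3J/K+1)$. For large $K$ and $J$ we conclude that
\begin{equation}\label{eq:drop}
F(s_1)-F(s_2)\ge\tfrac12c_1c_2JM.
\end{equation}

\Step{3}{magnifying one scale}
Let $s\in(s_1,s_2)$ be a density point of $G$ at which $F$ is differentiable. Put $\gamma=f'(s)$ and $T=X^\rho$, where $\rho\to0$ sufficiently slowly. Take an $s$-cell in which $A'$ is dense, and normalise coordinates to its box. For rational $t\in[0,1]$, define the new $t$-cells to be the old cells at a scale $s+\rho t+o(\rho)$ in $G$. They have length $\lesssim T^{-t}$ and width $\lesssim T^{-\gamma t}$, where $\lesssim$ now refers to $T$. Wildness gives (S2), and \eqref{eq:allcells} gives (S3).

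To verify (S1), fix $a$. Let $p_t$ be the polynomial of its $t$-cell, so that $p_0=0$, and let $p_{t,i}$ be the $i$th Taylor coefficient of $p_t$ at $x_a$. Interpolation gives $|p_{t,i}-p_{t',i}|\lesssim T^{it'-\gamma t}$ for $t<t'$. Summing over arbitrarily fine subdivisions improves this to
\[
|p_{t,i}-p_{t',i}|\lesssim T^{(i-\gamma)t}+T^{(i-\gamma)t'}.
\]
Thus $|p_{t,i}|\lesssim T^{(i-\gamma)t}$ for $i\ge\gamma$, and $|p_{t,i}-p_{1,i}|\lesssim T^{(i-\gamma)t}$ for $i<\gamma$. Put
\[
p_a(x)=y_a+\sum_{1\le i<\gamma}p_{1,i}(x-x_a)^i.
\]
Then $|p_a-p_t|\lesssim T^{-\gamma t}$ over the $t$-cell of $a$, which gives (S1).

Proposition~\ref{prop:spectrum} applies, and in the round case we are in its isotropic case. Together with \eqref{eq:nested}, it gives $-F'(s)\le3Ni_0(M+1)/\sigma$, where $i_0$ does not depend on $J$ in either case. Since $s_0$ is a density point, $[s_1,s_2]\setminus G$ has measure $o(K/J)$ as $J\to\infty$. Therefore
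\[
F(s_1)-F(s_2)\ll\frac KJ\cdot\frac{Ji_0M}\sigma+o\Bigl(\frac KJ\Bigr)\cdot J^2M=o(JM)
\]
as $J\to\infty$ with $K$ fixed. This contradicts \eqref{eq:drop}.
\end{proof}

\section{Lower bound}\label{sec:lower}

As in \cite{Sar2} and \cite{GM}, the abscissae will be integers, and $(\Delta y)^2$ will be comparable to $|\Delta x|$. The improvement comes from using two digits and a non-integer base.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The bound is trivial if $\delta>1/64$. Otherwise put $g=4\sqrt\delta\le1/2$ and $r=(1-g)/2$. Let $n$ be the largest integer with $Xr^{2(n-1)}\ge8$. To each $\omega\in\{0,1\}^n$ assign the point
\[
x=\Bigl\lfloor\frac X2(1-r^2)\sum_{i=0}^{n-1}\omega_ir^{2i}\Bigr\rfloor,\qquad y=\sqrt{\frac X8}\,(1-r)\sum_{i=0}^{n-1}\omega_ir^i.
\]
These points lie in the disc of radius $X$ about the origin.

Suppose that two sequences first differ at the index $i$, and put $\ell=Xr^{2i}/2\ge4$. Before rounding, their abscissae differ by an amount between $(1-2r^2)\ell\ge\ell/2$ and $\ell$. So $a=|\Delta x|$ is an integer in $[\ell/4,5\ell/4]$. Similarly $g^2\ell/4\le(\Delta y)^2\le\ell/4$. Hence $3\delta a\le(\Delta y)^2\le a$, and
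\[
(a+\delta)^2\le a^2+(\Delta y)^2\le(a+\tfrac12)^2.
\]
The $2^n$ points are therefore distinct and form a $\delta$-avoiding set. Finally, $r^{2n}<8/X$ and $\log(1/r)\le\log2+2g$. So $2^n\ge(X/8)^\kappa$, where
\[
\kappa=\frac{\log2}{2\log(1/r)}\ge\frac12-\frac g{\log2}\ge\frac12-6\sqrt\delta.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The constant $c$ in Theorem~\ref{thm:upper} comes from the elementary Lemma~\ref{lem:parabolic}, and could be computed. The implied constant comes from a compactness argument, and we have no bound for it. Our results leave the exact exponent open.

\begin{problem}
Does $\log N_2(X,\delta)/\log X$ converge as $X\to\infty$? If so, is the limit equal to $1/2-(\kappa+o(1))\sqrt\delta$ as $\delta\to0$, for some constant $\kappa$?
\end{problem}

Our proof is confined to the plane. In dimension three, the construction of Goenka and Moore \cite{GM} has $\Omega_\delta(X^{1-6\delta^{1/5}})$ points for small $\delta$, while in dimension four they reach linear size. Theorem~\ref{thm:upper} suggests that a loss in dimension three cannot be avoided.

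\begin{problem}
Is $N_3(X,\delta)=X^{1-\Theta(\sqrt\delta)}$ when $X$ is large in terms of $\delta$?
\end{problem}

\end{document}
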